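\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}

\title[Unstable elliptic equilibria from three degrees of freedom on]
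{Lyapunov unstable elliptic equilibria\\ from three degrees of freedom on}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $h$ be a real analytic function of the actions on $\R^{2d}$, $d\geq3$, with an
indefinite elliptic equilibrium at the origin. Under an explicit open and dense
torsion condition, we make the equilibrium Lyapunov unstable by an arbitrarily
small analytic perturbation that vanishes to any prescribed order. Such a result
was known for $d\geq5$, and there is none for $d=2$.

In particular, every frequency vector in $\R^3$ with nonzero coordinates of both
signs, Diophantine or not, is that of a Lyapunov unstable equilibrium of a real
entire Hamiltonian on $\R^6$.
\end{abstract}

\maketitle

\section*{Introduction}

An equilibrium of a flow is Lyapunov stable when each of its neighborhoods
contains a smaller one whose forward orbits never leave the first. We study this
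property at the origin of $\R^{2d}\simeq\C^d$ for real analytic Hamiltonians
\begin{equation}\tag{$*$}\label{star}
H(z)=\om\cdot I+O(|z|^3),\qquad I_j=\tfrac12|z_j|^2,\qquad \om\in(\R\setminus\{0\})^d .
\end{equation}
The frequency vector $\om$ is \emph{non-resonant} if its coordinates are
rationally independent, and \emph{indefinite} if they take both signs.

Two situations force stability. If $\om$ is not indefinite, $\pm H$ is a Lyapunov
function. If $d=2$ and the Birkhoff normal form (BNF) has torsion on the zero
energy level, invariant tori trap the nearby orbits \cite{A61}. Arnold conjectured
that instability is generic in the remaining case, where $d\geq 3$ and $\om$ is
indefinite \cite{A94}. In the $C^\infty$ category, Douady \cite{D} obtained
unstable examples with any non-degenerate BNF. He used infinitely many
perturbations with small supports, which have no analytic counterpart.

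The first analytic non-resonant examples are due to Fayad \cite{F}. They have an
arbitrary indefinite frequency vector if $d\geq4$, and a very Liouville one if
$d=3$. The case of Diophantine vectors in three degrees of freedom is left open
there. Recently Fayad, Paradela, Saprykina and Seara \cite{FPSS} went from
examples to an approximation theorem. For $d\geq5$, every function of the actions
in an open and dense set, with indefinite $\om$, is a limit of analytic
Hamiltonians that are unstable at the origin and have the same BNF up to a given
order. In both papers, some of the degrees of freedom serve only as parameters.

The aim of this paper is to prove the existence theorem for all indefinite
frequencies, and the approximation theorem, in the whole range $d\geq3$ of
Arnold's conjecture.

\section{Unstable equilibria and unstable tori. General statements}

\subsection{Lyapunov unstable equilibria}
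Let
\[
h(I)=\om\cdot I+\tfrac12Q(I,I)+O(|I|^3)
\]
be real analytic near $0\in\R^d$. We also write $h$ for the Hamiltonian
$h(I(z))$. Our only non-degeneracy assumption is
\begin{equation}\tag{$\mathcal T$}\label{tors}
\text{the restriction of $Q$ to the hyperplane $\om^\perp$ has rank at least $2$.}
\end{equation}
For $d\geq 3$ this is an open and dense condition on $Q$. For $d=3$ it is the
usual isoenergetic non-degeneracy. We denote by $B_r$ the open Euclidean ball of
radius $r$ in $\R^{2d}$.

\begin{mainthm}\label{thmA}
Let $d\geq3$, let $\om\in(\R\setminus\{0\})^d$ be indefinite, and let $h$ satisfy
\eqref{tors}. There is $r>0$ with the following property. For every $m\geq2$ there
are real entire functions $W$ on $\R^{2d}$, with $W(0)=0$ and arbitrarily small on
any given compact subset of $\C^{2d}$, such that for
\[
H=h+h^mW
\]
every neighborhood of the origin contains a point whose forward orbit leaves $B_r$.

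If $\om$ is non-resonant, one can require in addition that the BNF of $H$ diverge.
\end{mainthm}

The perturbations form a residual subset of a Banach space that we describe in
Section \ref{sec.ham}. Note that $H-h=O(|z|^{2m+1})$.

Take first $h=\om\cdot I+\frac12|I|^2$. If $\om$ is non-resonant, the BNF of $H$
has a non-degenerate Hessian. The origin is then KAM stable, meaning that
invariant Lagrangian tori have density one there (see \cite{EFK}). So all the
conclusions of \cite[Theorem A]{F} hold for $d=3$ with no arithmetic restriction.

\begin{coro}
For every $d\geq3$ and every indefinite $\om$, there is a real entire Hamiltonian
of the form \eqref{star} for which the origin is Lyapunov unstable. If $\om$ is
non-resonant, it can be chosen KAM stable and with a divergent BNF.
\end{coro}

Next, $h^mW$ is small on any bounded complex domain where $h$ is bounded. This
lowers the dimension in \cite[Theorem A]{FPSS} from five to three.

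\begin{coro}
Let $d\geq3$ and let $\om$ be indefinite. Let $h$ be a real function of the
actions, with frequency vector $\om$, that is bounded and holomorphic on a
polydisc centered at $0\in\C^{2d}$. Then $h$ is a uniform limit, on that polydisc,
of real analytic Hamiltonians \eqref{star} for which the origin is Lyapunov
unstable. If \eqref{tors} holds, they can be taken tangent to $h$ to any order,
with orbits that escape from a ball depending only on $h$.
\end{coro}

Finally, take for $h$ a truncated BNF, and transport $H$ back by the analytic
change of variables that produces the truncation. This gives a statement about
Hamiltonians that need not be integrable.

\begin{coro}
Let $d\geq3$ and let $H_0$ be a real analytic germ \eqref{star}, with $\om$
indefinite and non-resonant, whose BNF satisfies \eqref{tors}. Every finite jet of
$H_0$ at the origin is also the jet of a Lyapunov unstable real analytic germ.
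\end{coro}

The bound $d\geq3$ in Theorem \ref{thmA} is optimal. If $d=2$ and $Q$ does not
vanish on the line $\om^\perp$, every analytic $H=h+O(|z|^5)$ is stable
\cite{A61}. On the other hand, our examples are not explicit, unlike those of
\cite{F}. They are generic only in a special space of perturbations, so we do not
prove Arnold's conjecture itself.

\subsection{The case of quasi-periodic tori}
Let $\T=\R/2\pi\Z$. For invariant tori no sign condition is needed.

\begin{mainthm}\label{thmB}
Let $d\geq3$, $\om\in\R^d\setminus\{0\}$, and let $h$ satisfy \eqref{tors}. There
is $r>0$ with the following property. For every $m\geq2$ there are real entire
functions $W(\theta,I)$ on $\T^d\times\R^d$, arbitrarily small on any given
complex compact set, such that for $H=h+h^mW$ every neighborhood of the invariant
torus $\{I=0\}$ contains a point whose forward orbit leaves $\{|I|<r\}$.
\end{mainthm}

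The corresponding result for $d\geq5$ is \cite[Theorem C]{FPSS}. Analytic unstable
tori with special normal forms were built earlier in \cite{F,FF}.

\subsection{About the diffusion mechanism}
Our orbits drift along simple resonances, as in Arnold's example \cite{A64}. From
\cite{F} we take the idea of a conserved coupling parameter, whose small values
allow one to average out the perturbations already in place. From \cite{FPSS} we
take the plan of creating normally hyperbolic cylinders, one at a time, along a
sequence of resonances that approach the origin. Two changes make three degrees of
freedom sufficient.

First, the coupling parameter is the energy. On the level $H=s$, the Hamiltonian
$h+h^mW$ is a perturbation of $h$ of size $s^m$. No degree of freedom is spent on
the parameter.

Second, we do without any control of the splitting of separatrices. With a single
parameter, the splitting is expected to be exponentially small compared with terms
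that we do not control. This puts us outside the analytic genericity results for
a priori unstable systems \cite{CL,DZ}, which perturb a fixed hyperbolic
integrable system. The theorem of Gelfreich and Turaev \cite{GT}, used in
\cite{FPSS}, asks for a whole cylinder of transverse homoclinic points, which we
do not have either. Theorem \ref{drift} below gives generic drift with no
assumption on the splitting. Its proof has two parts.
\begin{itemize}
\item If there is no drift, an invariant curve of the cylinder is in the way, as
in the work of Moeckel and Le Calvez \cite{Mo,LC}. By a degree argument, some
\emph{arc} of this curve is sent into the curve by a \emph{local} scattering map.
\item One such arc is already an exceptional event. As in \cite{GT}, we see this
by comparing the curves in a two-parameter family that approximates a family of
smooth localized perturbations. Our comparison needs only one arc.
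\end{itemize}
The use of recurrence on the cylinder comes from \cite{GLS}. Labelling invariant
curves by their area, and studying the minima of a splitting potential, are ideas
found in \cite{CY}.

\section{The Hamiltonians}\label{sec.ham}

We fix $h$ and $m$ as in Theorem \ref{thmA}, and a ball $B_{r_0}$ on whose closure
$h(I(z))$ is analytic.

\subsection{A sequence of resonances}\label{sec.res}
Since $\om$ is indefinite, the vectors with positive coordinates form a nonempty
open subset of $\om^\perp$. By \eqref{tors}, one of them, $u$, satisfies
$Q(u,u)\neq0$ and lies in a plane of $\om^\perp$ on which $Q$ is non-degenerate.
Perturb the sum of this plane and $\R\om$ into a rational subspace, and move $u$
accordingly. We get a three-dimensional space $E\not\subset\om^\perp$, spanned by
the lattice $\cL=E\cap\Z^d$, such that $Q$ is non-degenerate on $E\cap\om^\perp$
and $u\in E\cap\om^\perp$. For $d=3$, simply $E=\R^3$.

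Choose $v\neq0$ in $E\cap\om^\perp$ with $Q(u,v)=0$, so that $Q(v,v)\neq0$. Choose
$n\in\cL$ with $n\cdot\om>0$. On the surface $\cS=\{I\in E:h(I)=0\}$, the functions
\[
\xi=\frac{u\cdot\nabla h}{Q(u,u)\;n\cdot\nabla h},\qquad
\zeta=\frac{v\cdot\nabla h}{n\cdot\nabla h}
\]
are coordinates near $0$, and the positive $\xi$-axis starts in the direction $u$.
Hence for small $\xi_0>0$ the following holds along the arc
$\Gamma_\infty=\{\zeta=0,\ 0\leq\xi\leq\xi_0\}$:
\begin{itemize}
\item all actions are positive when $\xi>0$, and the corresponding tori lie in
$B_{r_0}$;
\item $n\cdot\nabla h>0$, $D^2h(v,v)\neq0$, and $D^2h$ is non-degenerate on $T\cS$.
\end{itemize}
We fix $\xi_0$, and $r>0$ such that the torus over the endpoint $\xi=\xi_0$ lies
outside $\overline{B_r}$. These choices do not depend on $m$.

Every open cone of $E$ meets $\cL$. So there are primitive vectors $k_j\in\cL$
proportional to
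\[
v+\delta_j\,u/Q(u,u)+\delta_j'\,n,\qquad 0<\delta_j,\delta_j'<1/j .
\]
On $\cS$, the resonance $k_j\cdot\nabla h=0$ is the line
$\zeta+\delta_j\xi+\delta'_j=0$. These lines converge to the $\xi$-axis, and none
of them meets $\Gamma_\infty$. By compactness we obtain:

\begin{lemm}\label{arcs}
Given $\xi_1\in(0,\xi_0)$ and $j_0$, the following holds for large $j$ along the arc
$\Gamma_j=\{\zeta+\delta_j\xi+\delta_j'=0,\ \xi_1\leq\xi\leq\xi_0\}$.
\begin{enumerate}
\item The actions are positive, the tori lie in $B_{r_0}$, and $n\cdot\nabla h>0$.
\item $k_j\cdot\nabla h=0$, $D^2h(k_j,k_j)\neq0$, and $D^2h$ is non-degenerate on
$T\cS$.
\item $k_i\cdot\nabla h\neq0$ for all $i\leq j_0$.
\end{enumerate}
\end{lemm}

\subsection{The space of perturbations}
Call $\alpha-\alpha'\in\Z^d$ the \emph{harmonic} of the monomial
$z^\alpha\bar z^{\alpha'}$. Let $\cB$ be the space of real valued series
$\sum c_{\alpha\alpha'}z^\alpha\bar z^{\alpha'}$ with harmonics in $\cL$ and with
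finite norm
\[
\sum|c_{\alpha\alpha'}|\,(|\alpha|+|\alpha'|)! .
\]
It is a separable Banach space of real entire functions, and its norm controls the
supremum on every complex compact set. Let $\cB_0$ be the closed subspace of those
series whose harmonics are all nonzero multiples of vectors $k_j$. Polynomials are
dense in both spaces. We set
\begin{equation}\label{HFP}
H_{F,P}=h+h^m(F+hP),\qquad (F,P)\in\cB_0\times\cB .
\end{equation}
Theorem \ref{thmA} is contained in the following statement.

\begin{theo}\label{precise}
For every $\nu\geq1$, let $\cG_\nu$ be the set of $(F,P)$ such that $H_{F,P}$ has
an orbit segment in $B_{r_0}$ that starts in $B_{1/\nu}$ and ends outside
$\overline{B_r}$. Then $\cG_\nu$ is open and dense in $\cB_0\times\cB$.

If $\om$ is non-resonant, the BNF of $H_{F,P}$ diverges for a residual set of $(F,P)$.
\end{theo}

\section{Generic drift along a hyperbolic cylinder}\label{sec.model}

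This section can be read independently of the previous one.

\subsection{The model}
Let $\A=\T\times\R$, $0<T\leq1$, and $M=(\R/T\Z)\times\A$, with coordinates
$(t,x,y)$. On $M\times\R^2$ consider the flow $\varphi^\tau$, with $\dot t=1$, of
the time periodic Hamiltonian
\begin{equation}\label{model}
K=N(y)+\tfrac12p^2+V(q)+R(t,x,y,q,p),\qquad V(q)=-\tfrac12q^2+\tfrac13q^3 .
\end{equation}
Here $N$ is smooth and satisfies, for some $\kappa\geq1$,
\begin{equation}\label{twist}
|N''|\geq1/\kappa,\qquad |N^{(i)}|\leq\kappa\quad(2\leq i\leq10).
\end{equation}
The saddle $q=p=0$ has a homoclinic loop. It lies in the disc
$\mathbb D=\{q^2+p^2<4\}$ and crosses $p=0$ at $q=3/2$. Given $a<b$, let
\[
\cW=\{a-3<y<b+3,\ (q,p)\in\mathbb D\}.
\]
Let $\cR$ be the Banach space of $C^{10}$ functions supported in
$\{a-4\leq y\leq b+4,\ q^2+p^2\leq9\}$. We write $|R|_*$ for the supremum of the
derivatives of order at most $10$ in $(x,y,q,p)$ only.

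Let $\cO$ be an open subset of a separable Banach space. A $C^\infty$ map
$\cO\ni P\mapsto R_P\in\cR$ is an \emph{ample family} if each $R_P$ is $C^\infty$
and if, at each $P$, the closure of the range of the derivative contains all
$C^\infty$ functions with compact support in $\cW$.

\begin{theo}\label{drift}
There is $\eta_0>0$, depending only on $\kappa$, with the following property. Let
$(R_P)$ be an ample family with $|R_P|_*<\eta_0$. For an open and dense set of
$P\in\cO$, the Hamiltonian \eqref{model} has an orbit segment in $\cW$ that goes
from $\{y<a\}$ to $\{y>b\}$.
\end{theo}

It matters that $\eta_0$ does not depend on $T$, on $b-a$, or on the size of $N'$.
The symmetry $(x,y)\mapsto(-x,-y)$ gives the same statement for the opposite
direction. Openness is clear. Density will follow from Lemma \ref{generic} and
Propositions \ref{obstruction} and \ref{meagre}, by Baire's theorem.

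\subsection{The cylinder and its separatrices}
Let $\Sigma=\{p=0,\ |q-\frac32|<\frac14\}$. For small $\eta_0$ we have $\pa_qK>0$
on $\Sigma$. So $\Sigma$ is transverse to the flow, and $(t,x,y,K)$ are coordinates
on it. We use the following standard consequences of normal hyperbolicity, valid
for $|R|_*<\eta_0(\kappa)$.

\begin{enumerate}
\item[(H1)] There is an invariant graph $\Lambda$ over $M$, close to $q=p=0$. It
has local stable and unstable hypersurfaces $W^s_{\rm loc}$, $W^u_{\rm loc}$,
invariant in forward and backward time respectively. There are submersions
$\pi^{s,u}:W^{s,u}_{\rm loc}\to\Lambda$ that fix $\Lambda$, preserve $t$ and
commute with the flow. Their fibers $W^{s,u}_{\rm loc}(c)$ are curves. In the
relevant direction of time, the fibers contract at a rate at least $1/2$, and
tangent vectors to the hypersurface grow at a rate at most $1/100$.

\item[(H2)] Followed along the loop, inside $M\times\mathbb D$, the unstable and
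stable hypersurfaces first meet $\Sigma$ along graphs
\[
\Sigma^u=\{K=K^u(t,x,y)\},\qquad \Sigma^s=\{K=K^s(t,x,y)\}
\]
over $M$. Extend $\pi^{u,s}$ to them by the flow. For each fixed $t$, and in the
coordinates $(x,y)$, the maps $\pi^{u,s}:\Sigma^{u,s}\to\Lambda$ are $C^1$ close to
the identity and the graph $\Lambda$ is $C^1$ small, uniformly as $\eta_0\to0$. In
particular these maps are diffeomorphisms, and they move $y$ by less than $1$.

\item[(H3)] These objects are $C^5$ functions of the point and of $R\in\cR$. For
large $|y|$, where $y$ is conserved, they are those of the case $R=0$.

\item[(H4)] (Inclination lemma.) Let a curve in a slice $\{t={\rm const}\}$ cross
$W^s_{\rm loc}$ transversally at a point of $W^s_{\rm loc}(c)$. For large $\tau$ it
has a subarc that stays near $\Lambda$ until time $\tau$, and whose image by
$\varphi^\tau$ is at a $C^0$ distance from $W^u_{\rm loc}(\varphi^\tau c)$ that
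tends to $0$ as $\tau\to\infty$.
\end{enumerate}

For (H1)--(H3) see \cite{Fe,HPS}, and \cite{Sk,BLZ} for the uniform versions on
non-compact manifolds. One treats $R$ as an additional constant variable. For (H4)
see \cite{Sa}. To see why $\eta_0$ depends only on $\kappa$, apply the theory to
the maps of time $T'=T\lceil1/T\rceil\in[1,2]$, from any initial time. Their
derivatives are bounded in terms of $\kappa$, and are $O(\eta_0)$ close to those of
a product. The factor on $\A$ has derivative
\begin{equation}\label{shear}
\begin{pmatrix}1&T'N''(y)\\0&1\end{pmatrix},
\end{equation}
which is as close to an isometry as we wish for the norm
$|\delta x|+C(\kappa)|\delta y|$. No uniform bound on $t$-derivatives is claimed
or used.

We identify $\Sigma^u$ and $\Sigma^s$ with $M$. The form
$\lambda=y\,dx+p\,dq-K\,dt$ makes $(\Sigma,d\lambda)$ symplectic, and it restricts
on $\Sigma^{u,s}$ to $\lambda^{u,s}=y\,dx-K^{u,s}dt$. Let $X^{u,s}=\pa_t+\cdots$ be
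the vector fields on $M$ of the time periodic Hamiltonians $K^{u,s}$. Let
$\Phi^{u,s}_t:\A\to\A$ be their flows from time $0$ to time $t\in\R$. Put
\[
f=\Phi^u_T,\qquad \Delta=K^s-K^u,\qquad \Psi=(\pi^u)^{-1}\circ\pi^s:M\to M ,
\]
and let $\Psi_0$ be the restriction of $\Psi$ to $t=0$.

\begin{lemm}\label{exact}
The maps $\pi^u$ and $\pi^s$ conjugate the flows of $X^u$ and $X^s$ to the flow on
$\Lambda$. The form $\Psi^*\lambda^u-\lambda^s$ is exact.
\end{lemm}

\begin{proof}
This is classical, see \cite{DLS}. On $W^u_{\rm loc}$ the form
$d\lambda-(\pi^u)^*d\lambda$ is invariant. By the rates in (H1), it vanishes at the
points of $\Lambda$. It is therefore $O(e^{-\tau/2})$ along a backward orbit, while
the area spanned by two tangent vectors is $O(e^{\tau/50})$. So it vanishes
identically, and $\lambda^u-(\pi^u)^*\lambda$ is closed on $M$. This form is zero
for large $y$, hence exact. The same holds for $\pi^s$. Finally, the three vector
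fields span the kernels of the respective $2$-forms, and all have $\dot t=1$.
\end{proof}

By (H2), the maps of time $T'$ of $X^u$ and $X^s$, from any initial time, have
derivatives close to \eqref{shear}. They are area preserving twist maps, and
Birkhoff's theorem \cite{He,Ma} applies to them: \emph{if an invariant open subset
of $\A$ is homeomorphic to an annulus, contains a neighborhood of one end and
misses a neighborhood of the other, then its boundary is the graph of an
$\ell$-Lipschitz function.} Here $\ell$ depends only on $\kappa$.

By an \emph{invariant curve} we mean an $f$-invariant graph of an $\ell$-Lipschitz
function $\gamma:\T\to[a-1,b+1]$. We use the same letter for the function and its
graph.

\subsection{Scattering maps and generic properties}
A zero of $\Delta$ in $\{a-2<y<b+2\}$ is \emph{simple} if $X^u\Delta\neq0$ there,
and \emph{degenerate} otherwise. Note that $X^u\Delta=X^s\Delta$. Let
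$(t_0,\Phi^u_{t_0}c_0)$ be a simple zero. For $c$ near $c_0$ it continues to a zero
$z(c)=(t(c),\Phi^u_{t(c)}c)$. The associated local scattering map is
\begin{equation}\label{scat}
S(c)=\Psi_0\circ(\Phi^s_{t(c)})^{-1}\circ\Phi^u_{t(c)}(c).
\end{equation}
It preserves area. Indeed, the surface $\Pi=\{z(c)\}\subset\Sigma^u\cap\Sigma^s$ is
transverse to both flows, and $\lambda^u=\lambda^s$ on it.

\begin{lemm}\label{variation}
Let $R$ be $C^\infty$, and let $g$ be a $C^\infty$ function on $\Sigma$ with compact
support in $\Sigma\cap\cW$. There is a $C^\infty$ function $\dot R$ with compact
support in $\cW$, in whose direction the first variations are, up to sign
conventions,
\[
\dot K^u=0,\qquad \dot K^s=X^s(g|_{\Sigma^s}),\qquad \dot S=DS\cdot X_{g\circ z}.
\]
Here $X_{g\circ z}$ is the Hamiltonian vector field of $c\mapsto g(z(c))$.
\end{lemm}

\begin{proof}
Take $\dot R$ supported in a thin flow box just after $\Sigma$, with integral $g$
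along the orbits of the box. The box does not meet the local invariant manifolds,
nor the orbit segments from $W^u_{\rm loc}$ to $\Sigma^u$. So $K^u$ and $\pi^u$ do
not change. To first order, the transition map through the box is precomposed with
the flow of the Hamiltonian vector field $X_g$ on $\Sigma$. Thus $\Sigma^s$ moves
with velocity $-X_g$. The variation of $K^s$ is then the Poisson bracket of $g$
with $K-K^s$, which is the second formula.

Along $\Pi$ we have the symplectically orthogonal splitting
$T\Sigma=T\Pi\oplus\langle X^u,X^s\rangle$. The component of $X_g$ along $X^u$ is
absorbed by a change of $t(c)$. The component along $X^s$ has no effect on $S$. The
component in $T\Pi$ is the Hamiltonian vector field of $g|_\Pi$. This gives the
third formula.
\end{proof}

\begin{lemm}\label{generic}
For a residual set of $P\in\cO$:
\begin{enumerate}
\item[(G1)] no orbit of $X^u$ contains three distinct degenerate zeros of $\Delta$;
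\item[(G2)] every invariant curve has an irrational rotation number.
\end{enumerate}
\end{lemm}

\begin{proof}
We use the parametric transversality theorem \cite{AR}. Let $\Theta$ be a $C^1$ map
from an open subset of $\cO\times\R^k$ to $\R^l$, with $k\leq l$, that has $0$ as a
regular value. Then $0$ is a regular value of $\Theta(P,\cdot)$ for a residual set
of $P$. Our maps depend on $P$ through $R_P$, and a dense subspace of $\R^l$ is all
of $\R^l$. By ampleness, it is therefore enough to check surjectivity with smooth
variations $\dot R$ supported in $\cW$. (This way of reaching the analytic category
is well known, see \cite{BT,GT,DZ}.)

For (G1), let $z_i=(t_i,\Phi^u_{t_i}c)$ and
\[
\Theta(P,c,t_1,t_2,t_3)=\big(\Delta(z_i),X^u\Delta(z_i)\big)_{i=1,2,3}\in\R^6,
\]
on the open set where the $z_i$ are distinct points of $\{a-2<y<b+2\}$. Apply Lemma
\ref{variation} with $g$ a function of $(t,x,y)$ near these points. The field $X^u$
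does not vary. Since $X^s\neq0$, the $1$-jets of $\dot\Delta=X^sg$ at the $z_i$ can
be prescribed freely. So $0$ is a regular value. As $5<6$, the map
$\Theta(P,\cdot)$ has no zero for generic $P$.

For (G2), let $\Phi$ be the time $T$ map of $K$ on $\{t=0\}$. The Kupka--Smale
argument \cite{Ro} gives two generic properties:
\begin{itemize}
\item if a point of $\cW$ has minimal period $n$, then $1$ is not an eigenvalue of
$D\Phi^n$ there;
\item stable and unstable manifolds of hyperbolic periodic points are transverse at
their intersection points in $\cW$.
\end{itemize}
For the first, $\Theta$ is $\Phi^n-{\rm Id}$. For the second, it is the difference
of local parametrizations of the two manifolds, and countably many such maps
suffice. In both cases there is a small ball in $\cW$ that the periodic or
heteroclinic orbit crosses only once. Variations supported in that ball displace
the orbit in any prescribed direction, so $0$ is a regular value.

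Assume these properties, and let $\gamma$ be an invariant curve with rational
rotation number. Its periodic points have a common minimal period $n$. Through
$\pi^u$ they are periodic points of $\Phi$ in $\cW$, so there are finitely many. At
each of them, $Df^n$ preserves the convex cone spanned by the right tangent
directions of $\gamma$, and so has a positive eigenvalue. This eigenvalue is not
$1$. Hence the point is hyperbolic for $f^n$, and by normal hyperbolicity also for
$\Phi^n$. An arc of $\gamma$ between consecutive periodic points now gives
uncountably many heteroclinic or homoclinic points. This contradicts
transversality.
\end{proof}

\subsection{The obstruction to drift}
We call $P$ \emph{exceptional} if there are an invariant curve $\gamma$ with
irrational rotation number, a point $c_0$ in the minimal set of $f|_\gamma$, and a
simple zero $(t_0,\Phi^u_{t_0}c_0)$, such that the map \eqref{scat} sends a
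neighborhood of $c_0$ in $\gamma$ into $\gamma$.

\begin{prop}\label{obstruction}
If $P$ satisfies {\rm(G1)} and {\rm(G2)}, and no orbit segment in $\cW$ goes from
$\{y<a\}$ to $\{y>b\}$, then $P$ is exceptional.
\end{prop}

\begin{proof}
\noindent\textbf{1. The accessible set.}
Let $\cU$ be the set of endpoints of the orbit segments that start in $\{y<a\}$ and
stay in $M\times\mathbb D$. It is open, and by assumption $\cU\subset\{y\leq b\}$.
The set $D=\pi^s(\cU\cap W^s_{\rm loc})$ is open in $\Lambda$, forward invariant,
and contains $\Lambda\cap\{y<a\}$.

The flow on $\Lambda$ preserves a volume, and $\Lambda$ is exhausted by compact
invariant sets. So recurrent points are dense in $D$. It follows that $\overline D$
is invariant in both directions of time, and that
$\overline D\subset\overline{\cU}$. Define closed subsets of $M$ by
\[
D^u=(\pi^u)^{-1}(\overline D),\qquad D^s=(\pi^s)^{-1}(\overline D).
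\]
They are invariant under $X^u$ and $X^s$ respectively, and $\Psi(D^s)=D^u$. Both
contain $\{y\leq a-1\}$ and lie in $\{y\leq b+1\}$. Also
$\cU\cap\Sigma^s\subset D^s$. We claim:

\smallskip
\noindent(J) \emph{If $\Delta$ takes both signs on a compact orbit segment of $X^u$
in $D^u$, then this segment contains a zero of $\Delta$ that belongs to $D^s$.}
\smallskip

If $c\in D$ is recurrent, (H4) shows that $W^u_{\rm loc}(c)$ is a uniform limit of
arcs contained in $\cU$. By continuity of the fibers, the same is true for every
$c\in\overline D$. Regard the segment as a curve in $\Sigma^u$, and flow its points
back by $\varphi$ to a common, very negative time. By Lemma \ref{exact} we get an
arc in a single fiber $W^u_{\rm loc}(c)$, with $c\in\overline D$. Push the
approximating arcs forward to $\Sigma$. We find that the segment is a uniform limit
of arcs in $\cU\cap\Sigma$. The function $K-K^s$ equals $-\Delta$ on $\Sigma^u$, so
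it changes sign on these arcs. They therefore meet $\cU\cap\Sigma^s$. A limit of
the intersection points proves (J).

\medskip
\noindent\textbf{2. An invariant curve.}
Let $D_0=D^u\cap\{t=0\}$. Let $C$ be the component of $D_0$ that contains
$\{y\leq a-1\}$. The component of $\A\setminus C$ that contains $\{y>b+1\}$ is an
$f$-invariant open annulus. By Birkhoff's theorem, its boundary is an invariant
curve $\gamma\subset C$, and $C$ has no point above $\gamma$. Therefore:

\smallskip
\noindent(B) \emph{A connected subset of $D_0$ that meets $\gamma$ has no point
strictly above $\gamma$.}
\smallskip

Let $L^u\subset M$ be the torus swept out by $\gamma$ under $X^u$, and let
$L^s=\Psi^{-1}(L^u)$. We have $L^u\subset\pa D^u\subset\{a-1\leq y\leq b+1\}$. By
Birkhoff's theorem at each time $t$, these tori are graphs of functions
$y^u(\theta)$ and $y^s(\theta)$ of $\theta=(t,x)$. The functions are Lipschitz in
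$x$, and by invariance also in $t$. Invariance means that
$\pa_ty^u+\pa_x[K^u(\theta,y^u)]=0$ almost everywhere, and likewise for $y^s$. So
$\lambda^u|_{L^u}$ and $\lambda^s|_{L^s}$ are closed Lipschitz forms in $\theta$.
By Lemma \ref{exact} they have the same periods. Their difference is thus the
differential of a doubly periodic $C^{1,1}$ function $U$ on $\R^2$:
\[
U_x=y^u-y^s,\qquad U_t=K^s(\theta,y^s)-K^u(\theta,y^u).
\]
Put $\hat\Delta(\theta)=\Delta(\theta,y^u(\theta))$. Then
\begin{equation}\label{split}
\hat\Delta=U_t+e\,U_x,\qquad
e=\int_0^1\pa_yK^s\big(\theta,y^s+\tau(y^u-y^s)\big)\,d\tau .
\end{equation}
In the rest of the proof, ``orbit'' refers to the flow on the $\theta$-plane lifted
from $X^u|_{L^u}$. By (G2) each orbit projects injectively to $L^u$. By (G1), all
the zeros of $\hat\Delta$ on an orbit are simple, with at most two exceptions. In
particular $\hat\Delta$ does not vanish identically on any orbit segment.

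\medskip
\noindent\textbf{3. No regular level set of $U$ contains a closed curve in $\R^2$.}
Consider the closed set
\[
Y=\{\theta:\ \hat\Delta(\theta)=0,\ (\theta,y^u(\theta))\in D^s\}.
\]
Let $\theta\notin Y$, and take a flow box around $\theta$ that misses $Y$. By (J),
$\hat\Delta$ does not take both signs on any segment of the box. It is nonzero
somewhere on the segment through $\theta$, say positive. It is then positive
somewhere on each nearby segment, so $\hat\Delta\geq0$ near $\theta$.

The zeros of $\hat\Delta$ have empty interior. Hence there is a locally constant
function $\iota:\R^2\setminus Y\to\{\pm1\}$ with $\iota\hat\Delta\geq0$. Define
$\tilde\Delta=\iota\min(1,\operatorname{dist}(\cdot,Y))$ off $Y$, and
$\tilde\Delta=0$ on $Y$. This function is continuous, it vanishes exactly on $Y$,
and it has the sign of $\hat\Delta$ wherever $\hat\Delta\neq0$.

Suppose that a regular level set of $U$ contains a Jordan curve. The gradient of
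$U$ is normal to this $C^1$ curve, so its winding number is nonzero. By
\eqref{split}, the same holds for $(\hat\Delta,U_x)$. It then holds for
$(\tilde\Delta,U_x)$, since the linear homotopy between these two maps has no zero
on the curve. For small $\rho_0>0$, the equation
\[
(\tilde\Delta,U_x)=(0,\rho),\qquad 0\leq\rho\leq\rho_0,
\]
thus has no solution on the curve and has nonzero degree inside it. By the
Leray--Schauder continuation theorem \cite{LS}, some continuum (a compact connected
set) of solutions joins $\rho=0$ to $\rho=\rho_0$.

The graph of $y^u$ over this continuum is a connected subset of $D^s$. It meets
$L^s$ and has a point strictly above $L^s$. Apply $\Psi$, and flow by $X^u$ to time
$0$. This is a continuous operation because $t$ is lifted to $\R$. The resulting
subset of $D_0$ contradicts (B).

\medskip
\noindent\textbf{4. The minima of $U$.}
Let $\cZ\subset\R^2$ be the set where $U$ attains its minimum, and fix
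$\theta_0\in\cZ$. On $\cZ$ we have $\hat\Delta=0$ and $y^u=y^s$. Let $Z_\rho$ be
the component of $\theta_0$ in $\cZ\cap\{|\theta-\theta_0|\leq\rho\}$.

For every $\rho$, the set $Z_\rho$ reaches the circle $|\theta-\theta_0|=\rho$.
Otherwise $\theta_0$ has a bounded open neighborhood $O$ with
$\pa O\cap\cZ=\emptyset$. The critical values of a $C^{1,1}$ function on $\R^2$
have measure zero \cite{Ba}. So $U$ has a regular value strictly between $\min U$
and $\min_{\pa O}U$. The part of that level set inside $O$ is a nonempty compact
curve without boundary, contrary to Step 3.

The circle homeomorphism $f|_\gamma$ is semi-conjugate to an irrational rotation.
Lift the semi-conjugacy, and extend it to a continuous function
$\sigma:\R^2\to\R$ that is constant on orbits. It is nondecreasing in $x$, and
locally constant off the orbits of the minimal set. The deck transformations add to
$\sigma$ the elements of a dense subgroup of $\R$. All but countably many level
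sets of $\sigma$ are single orbits. The others are strips bounded by two orbits.
The width of such a strip tends to $0$ as $|t|\to\infty$, because its sections at
the times in $T\Z$ are disjoint in $\T$.

Suppose that $\sigma$ is constant on every $Z_\rho$. Then $\bigcup_\rho Z_\rho$ is
an unbounded connected subset of one level set. So there is an orbit $(t,x(t))$
whose distance to $\cZ$ tends to $0$ as $t\to+\infty$ or as $t\to-\infty$. Passing
to a limit modulo deck transformations, we find an orbit segment in $\cZ$. This is
excluded by Step 2. Hence there is a continuum $Z\subset\cZ$ such that $\sigma(Z)$
is a nontrivial interval.

\medskip
\noindent\textbf{5. Conclusion.}
Take a level set of $\sigma$ that is a single orbit. It meets infinitely many deck
translates of $Z$. Since $Z$ is compact, this gives infinitely many points of the
orbit. One of them, $\theta_1$, is a simple zero. After translating $Z$ we may
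assume that $\theta_1\in Z$.

Near $\theta_1$, the zero set of $\hat\Delta$ is an arc of simple zeros. It consists
of the projections of the points $z(c)$, for $c$ in an arc of $\gamma$. A
nontrivial continuum contains arbitrarily small nontrivial continua through each of
its points. So $Z$ contains a nontrivial subarc containing $\theta_1$. There
$y^u=y^s$, that is, $z(c)\in L^s$, and therefore $S(c)\in\gamma$. By the choice of
the level set, $\sigma$ is not constant on this subarc. Hence the corresponding arc
of $\gamma$ has a point of the minimal set in its interior, and $P$ is exceptional.
\end{proof}

\subsection{Exceptional parameters are rare}

\begin{prop}\label{meagre}
The exceptional parameters form a meagre subset of $\cO$.
\end{prop}

We have no useful estimate on how an invariant curve moves with $P$. The next lemma
replaces it. It is accurate at the points where two curves almost cross.

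Let $\Xi_P=(X_P,Y_P)$ be area preserving maps from a compact rectangle
$\cI\times\cJ$ to $\R^2$, of class $C^3$ in the point and in $P$ near $P_0$. Choose
a primitive $A_P$ of $Y_P\,dX_P-y\,dx$ that vanishes at a fixed point, and put
\[
G_P=\pa_PA_P-Y_P\,\pa_PX_P .
\]
In a direction $v$ we have $d(G_P\,v)=\dot Y\,dX-\dot X\,dY$. So, up to sign,
$G_P\,v$ is a Hamiltonian for the vector field $D\Xi^{-1}\dot\Xi$.

\begin{lemm}\label{transport}
Let $P,\tilde P$ be close to $P_0$. Let $\gamma,\tilde\gamma:\R\to\R$ be
$\ell$-Lipschitz functions that map $\cI$ into $\cJ$, with
$\Xi_P(\gamma|_\cI)\subset\gamma$ and
$\Xi_{\tilde P}(\tilde\gamma|_\cI)\subset\tilde\gamma$. Let $w$ be a primitive of
$\tilde\gamma-\gamma$. There is a number $e_0$ such that for $x\in\cI$,
$c=(x,\gamma(x))$ and $\bar x=X_P(c)$,
\[
\big|w(\bar x)-w(x)-e_0-G_P(c)(\tilde P-P)\big|
\leq C\big(w'(x)^2+\|\tilde P-P\|^2\big).
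\]
The constant $C$ depends only on $\ell$ and on the family $\Xi$.
\end{lemm}

\begin{proof}
Write $w=\tilde u-u$, with $u'=\gamma$ and $\tilde u'=\tilde\gamma$. Let
$\tilde c=(x,\tilde\gamma(x))$ and $\tilde x=X_{\tilde P}(\tilde c)$. Integrating
$dA$ along the two graphs gives
\[
u(\bar x)=u(x)+A_P(c)+{\rm const},\qquad
\tilde u(\tilde x)=\tilde u(x)+A_{\tilde P}(\tilde c)+{\rm const}.
\]
Let $\epsilon=|w'(x)|+\|\tilde P-P\|$. We have $\tilde x-\bar x=O(\epsilon)$ and
$\tilde\gamma(\tilde x)=Y_{\tilde P}(\tilde c)=Y_P(c)+O(\epsilon)$. As
$\tilde\gamma$ is Lipschitz,
\[
\tilde u(\tilde x)-\tilde u(\bar x)=Y_P(c)(\tilde x-\bar x)+O(\epsilon^2).
\]
Since $\pa_yA_P=Y_P\,\pa_yX_P$, Taylor's formula gives
\[
A_{\tilde P}(\tilde c)-A_P(c)
=Y_P(c)(\tilde x-\bar x)+G_P(c)(\tilde P-P)+O(\epsilon^2).
\]
The lemma follows by subtraction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{meagre}]
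\noindent\textbf{1. Localization.}
Consider the quadruples $(P,\gamma,x_0,t_0)$ that occur in the definition of an
exceptional parameter, where $c_0=(x_0,\gamma(x_0))$. Let $\mathcal E_j$ be the set
of those for which $t_0$ extends to a continuous family of zeros $t(c)$ over the
arc $|x-x_0|\leq1/j$ of $\gamma$, and \eqref{scat} sends this arc into $\gamma$.
Every quadruple lies in some $\mathcal E_j$. With the uniform distance on curves,
$\mathcal E_j$ is a separable metric space. By the Lindel\"of property, it is
enough to show that each $(P_0,\gamma_0,x_0,t_0)\in\mathcal E_j$ has a neighborhood
whose projection to $\cO$ is nowhere dense.

The implicit function theorem defines $S_P$, for $P$ near $P_0$, on a compact
rectangle $\cI\times\cJ$ centered at $c_0$. We take $|\cI|<1/j$ and
$\gamma_0(\cI)\subset\operatorname{int}\cJ$. For a nearby quadruple of
$\mathcal E_j$, the family of zeros over $\cI$ is the one given by the implicit
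function theorem, by local uniqueness and connectedness. For small $\rho>0$, let
$\cN_\rho$ be the set of pairs $(P,\gamma)$ such that $\gamma$ is an invariant
curve of $f_P$ and
\[
\|P-P_0\|\leq\rho,\qquad \|\gamma-\gamma_0\|_{C^0}\leq\rho,\qquad
S_P(\gamma|_\cI)\subset\gamma .
\]
Its projection to $\cO$ is closed, by the Arzel\`a--Ascoli theorem. It remains to
show that this projection has empty interior for some $\rho$.

\medskip
\noindent\textbf{2. Two directions of perturbation.}
The minimal set of $\gamma_0$ has no isolated point. Choose three distinct points
$c^0,c^1,c^2$ of it over the interior of $\cI$. For $i=1,2$ let $g_i$ be a function
as in Lemma \ref{variation}, equal to $1$ near $z(c^i)$ and to $0$ near the two
other points $z(c^k)$. Choose small open intervals $\cI_0,\cI_1,\cI_2\subset\cI$
around the abscissas of the $c^k$, such that both functions $g_i\circ z$ are
constant near the closure of each arc $\gamma_0|_{\cI_k}$.

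Every forward orbit in $\gamma_0$ accumulates on the whole minimal set. By
compactness there is $n_0$ such that every orbit in $\gamma_0$ visits each
$\gamma_0|_{\cI_k}$ within $n_0$ iterates. This remains true for
$(P,\gamma)\in\cN_\rho$ if $\rho$ is small.

Below, $C$ denotes constants that depend only on the choices made so far. Let
$\eta\in(0,1)$ be small. Write $G^f$ and $G^S$ for the functions $G$ of $f_P$
(lifted to $[0,2\pi]\times[a-2,b+2]$) and of $S_P$. By ampleness, there are vectors
$v_1,v_2$ whose images under the derivative of $P\mapsto R_P$ at $P_0$ are as close
as we wish to the variations given by Lemma \ref{variation} for $g_1,g_2$. Fix
them, with suitable signs, and then take $\rho$ small. For $(P,\gamma)\in\cN_\rho$
we obtain, up to additive constants that do not depend on the point or on $k$,
\begin{equation}\label{Gs}
|G^f_P\,v_i|\leq\eta\ \text{ on }\gamma,\qquad
|G^S_P\,v_i-\delta_{ik}|\leq\eta\ \text{ on }\gamma|_{\cI_k},
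\end{equation}
where $\delta_{ik}$ is the Kronecker symbol.

\medskip
\noindent\textbf{3. Separation of the mean heights.}
Let $(P,\gamma)$ and $(\tilde P,\tilde\gamma)$ be in $\cN_\rho$, with
$\tilde P=P+s_1v_1+s_2v_2$. Assume that $\delta=\max(|s_1|,|s_2|)\in(0,1)$ is so
small that $\|\tilde P-P\|^2\leq\eta\delta$. Writing $\langle\cdot\rangle$ for the
mean over $\T$, we claim that
\begin{equation}\label{sep}
|\langle\tilde\gamma\rangle-\langle\gamma\rangle|>\eta\delta .
\end{equation}

Suppose not. Let $w$ be a primitive of
$\tilde\gamma-\gamma-\langle\tilde\gamma-\gamma\rangle$. It is periodic, and Lemma
\ref{transport} applies to it with an additional error $C\eta\delta$. Let $w_+$ and
$w_-$ be its maximum and minimum. Since $w'$ is $2\ell$-Lipschitz,
\begin{equation}\label{glaeser}
w'(x)^2\leq4\ell\,|w(x)-w_\pm|\qquad\text{for both signs and all }x.
\end{equation}

Apply Lemma \ref{transport} to $f$. By \eqref{Gs}, there is a number $e_0$ with
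\[
|w(\bar x)-w(x)-e_0|\leq C\big(w'(x)^2+\eta\delta\big)\qquad\text{for all }x.
\]
Evaluating at a maximum and at a minimum of $w$ shows that
$|e_0|\leq C\eta\delta$. With \eqref{glaeser} we get
\[
|w(\bar x)-w_\pm|\leq C\big(|w(x)-w_\pm|+\eta\delta\big).
\]
Start from an extremum and iterate at most $n_0$ times. We find in each $\cI_k$ two
points $x_k^\pm$ with $|w(x_k^\pm)-w_\pm|\leq C\eta\delta$. By \eqref{glaeser},
$w'(x_k^\pm)^2\leq C\eta\delta$ as well.

Now apply Lemma \ref{transport} to $S$ at the points $x_k^+$ and $x_l^-$, and
subtract. With $s_0=0$, and bars denoting images under $S_P$, \eqref{Gs} gives
\[
w_+-w_-\ \geq\ w(\bar x_k^+)-w(\bar x_l^-)\ \geq\ w_+-w_-+s_k-s_l-C\eta\delta .
\]
This holds for all $k,l\in\{0,1,2\}$, so $\delta\leq C\eta\delta$. The constant $C$
does not depend on $\eta$, $v_1$ or $v_2$. Having chosen $\eta<1/C$, we reach a
contradiction, and \eqref{sep} is proved.

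\medskip
\noindent\textbf{4. Counting.}
If the projection of $\cN_\rho$ had an interior point, it would contain a small
square with sides parallel to $v_1$ and $v_2$. Take an $n\times n$ grid in this
square, and one curve for each point of the grid. By \eqref{sep}, the means of
these curves are $n^2$ points of $[a-1,b+1]$ at mutual distances at least
${\rm const}/n$. This is impossible for large $n$.
\end{proof}

The proof of Theorem \ref{drift} is complete.

\section{Proofs of Theorems \ref{precise} and \ref{thmB}}

\subsection{Proof of Theorem \ref{precise}: instability}
The set $\cG_\nu$ is open, by continuous dependence of orbits on the Hamiltonian.
To prove density, fix $(F,P_0)$ with $F$ a polynomial. Its harmonics are nonzero
multiples of $k_1,\dots,k_{j_0}$, for some $j_0$. Take $\xi_1$ small and then $j$
large, so that Lemma \ref{arcs} applies and the tori over the two ends of
$\Gamma_j$ lie in $B_{1/\nu}$ and outside $\overline{B_r}$ respectively. Write
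$k=k_j$.

We will construct $F_*\in\cB_0$ such that, for every $c\in(0,1]$, there are $P$
arbitrarily close to $P_0$ with $(F+cF_*,P)\in\cG_\nu$. This implies density.

\medskip
\noindent\textbf{1. Coordinates near the resonance.}
On $\Gamma_j$ we have $n\cdot\nabla h>0=k\cdot\nabla h$. The class of $n$ in
$\cL/\Z k$ is thus nonzero, and it is a positive multiple of a primitive class. So
$\cL$ has a basis $(l_0,l_1,l_2)$ with $l_2=k$ and $l_0\cdot\nabla h>0$ on
$\Gamma_j$.

Let $\theta$ be the angles conjugate to $I$. The Hamiltonians \eqref{HFP} depend on
$\theta$ only through $\psi_i=l_i\cdot\theta$. Hence $\{I\in E\}$ is invariant.
Writing $I=\sum J_il_i$ there, we get a Hamiltonian system in
$(\psi,J)\in\T^3\times\R^3$, whose orbits lift to orbits of the original system. We
work over a small compact neighborhood of $\Gamma_j$ in $E$.

For $l\in\cL$, the space $\cB$ contains the real and imaginary parts of
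$e^{il\cdot\theta}\prod_i I_i^{|l^{(i)}|/2}$ times any polynomial in $I$, where the
$l^{(i)}$ are the coordinates of $l$. The actions are positive on our neighborhood.
Therefore, in every $C^N$ norm:
\begin{itemize}
\item the elements of $\cB$ are dense among the smooth functions of $(\psi,J)$;
\item the polynomials with harmonics in $\Z k\setminus\{0\}$ are dense among the
smooth functions of $(\psi_2,J)$ with zero mean in $\psi_2$.
\end{itemize}

Since $\pa_{J_0}h>0$, the level $\{h=s\}$ is locally a graph
$J_0=-\cK_s(J_1,J_2)$ for small $s$. The Hessian of $\cK_0$ is
$D^2h|_{T\cS}/\pa_{J_0}h$. By Lemma \ref{arcs}, along $\Gamma_j$,
\[
\pa_{J_2}\cK_0=0,\qquad\pa^2_{J_2}\cK_0\neq0,\qquad\det D^2\cK_0\neq0 .
\]
In particular $J_1$ is strictly monotone along $\Gamma_j$, with range a compact
interval $\cJ$, and the graph representation is valid near the whole arc. For
$J_1$ near $\cJ$, let $\varpi_s(J_1)$ be the critical point of $\cK_s(J_1,\cdot)$.
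Then
\[
\cK_s=N_s(J_1)+\tfrac12A_s(J_1)(J_2-\varpi_s)^2+O(|J_2-\varpi_s|^3),
\]
with $A_s\neq0$ and $N_s''=\det D^2\cK_s/A_s\neq0$. Let $\iota=\pm1$ be the sign of
$A_0$. Put $\beta(J_1)=\varrho\,|A_0(J_1)|^{1/2}$, where the constant
$\varrho\in(0,1]$ is so small that $3\beta<\pi$.

Extend $N_s$ from a neighborhood of $\cJ$ to $\R$, in such a way that
$\varrho^2N_s$ satisfies \eqref{twist} with one $\kappa$ for all small $s$. This
fixes the number $\eta_0$ of Theorem \ref{drift}.

\medskip
\noindent\textbf{2. The resonant term.}
Let $\tilde V(J_1,\psi_2)$ be smooth, periodic with zero mean in $\psi_2$, and equal
to $V(\psi_2/\beta)$ for $|\psi_2|\leq3\beta$. Choose a polynomial $F_*$ with
harmonics in $\Z k\setminus\{0\}$ such that
\begin{equation}\label{approx}
\|F_*/\pa_{J_0}h-\iota\tilde V\|_{C^{10}}\leq\eta_1 .
\end{equation}
The number $\eta_1$ will be fixed in Step 4, independently of $c$ and $s$.

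\medskip
\noindent\textbf{3. Reduction and averaging.}
Fix $c$, let $H=H_{F+cF_*,P}$, and consider the level $H=s$, with $s>0$ small. Put
$\eps=s^m$. On this level, near $\Gamma_j$, we have $\pa_{J_0}H>0$ and, because
$m\geq2$,
\[
h=s-\eps(F+cF_*)+O(\eps s).
\]
Here and below, the remainders are estimated with any fixed number of derivatives,
uniformly for $P$ near $P_0$. The level is a graph $J_0=-\cK$. Its orbits,
parametrized by the increasing angle $\psi_0$, are those of the time periodic
Hamiltonian
\[
\cK=\cK_s(J_1,J_2)+\eps\,\frac{F+cF_*}{\pa_{J_0}h}\Big|_{h=s}+O(\eps s).
\]

By Lemma \ref{arcs}(3), we have $l\cdot\nabla h\neq0$ near $\Gamma_j$ for each of
the finitely many harmonics $l$ of $F$. So the equation
\[
\big(\pa_{\psi_0}+\pa_{J_1}\cK_s\,\pa_{\psi_1}+\pa_{J_2}\cK_s\,\pa_{\psi_2}\big)\chi
=\frac{F}{\pa_{J_0}h}\Big|_{h=s},
\]
whose divisors are $l\cdot\nabla h/\pa_{J_0}h$, has a smooth solution that is
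bounded with its derivatives as $s\to0$. The function $\eps\chi$ generates a time
periodic symplectic change of variables. It is $O(\eps)$ close to the identity and
does not depend on $P$. It removes $F$ up to $O(\eps^2)$, and leaves
\begin{equation}\label{averaged}
\cK_s(J_1,J_2)+c\eps\,\frac{F_*}{\pa_{J_0}h}\Big|_{h=s}+O(\eps s).
\end{equation}

\medskip
\noindent\textbf{4. Rescaling.}
Put $\mu=\iota\varrho\sqrt{c\eps}$, and introduce $(t,x,y,q,p)$, with
$q^2+p^2\leq9$, by
\begin{gather*}
J_1=\mu y,\qquad J_2=\varpi_s+\mu p/\beta,\qquad \psi_0=\varrho t/\sqrt{c\eps},\\
\psi_1=x-\varpi_s'\beta q+\mu(\beta'/\beta)pq,\qquad \psi_2=\beta q .
\end{gather*}
Here $\varpi_s$, $\beta$ and their derivatives are evaluated at $J_1$. A direct
computation shows that $J_1d\psi_1+J_2d\psi_2-\mu(y\,dx+p\,dq)$ is exact. The new
Hamiltonian is therefore \eqref{averaged} divided by $\iota c\eps$, that is,
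\[
N(y)+\tfrac12p^2+V(q)+\tilde R_P,\qquad N(y)=N_s(\mu y)/(\iota c\eps).
\]
Its period is $T=2\pi\sqrt{c\eps}/\varrho$, which is less than $1$ for small $s$.
Since $N''(y)=\iota\varrho^2N_s''(\mu y)$ and $|\mu|\leq1$, the bounds
\eqref{twist} hold. Let $[a,b]=\mu^{-1}\cJ$. For small $s$, the change of variables
is defined for $a-5\leq y\leq b+5$.

The remainder $\tilde R_P$ has four sources. With derivatives up to order $10$ in
$(x,y,q,p)$, their sizes are:
\begin{itemize}
\item $C\eta_1$ for the error in \eqref{approx}, with $C$ independent of $F_*$, $c$
and $s$;
\item $O(s)$ for the difference between $A_s$ and $A_0$;
\item $O(|\mu|)$ for the cubic term of $\cK_s$;
\item $O(s/c)$ for the remainder in \eqref{averaged}.
\end{itemize}
Multiply $\tilde R_P$ by a cut-off function of $(y,q,p)$, equal to $1$ on $\cW$ and
with derivatives bounded by absolute constants, to get $R_P\in\cR$. We choose first
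$\eta_1$, and then, given $F_*$ and $c$, the energy $s$, so that
$|R_P|_*<\eta_0$ for all $P$ in a neighborhood $\cO$ of $P_0$ in $\cB$.

\medskip
\noindent\textbf{5. Conclusion.}
The energy $s$ is now fixed. By the implicit function theorem, $R_P$ is $C^\infty$
jointly in $P$ and the point. The derivative of $\cK$ in a direction $\dot P\in\cB$
is the restriction to the level of
\[
h^{m+1}\dot P/\pa_{J_0}H .
\]
The factor $h$ does not vanish on the level, the functions $\dot P$ are dense by
Step 1, and our changes of variables do not depend on $P$. So the family $(R_P)$ is
ample.

By Theorem \ref{drift}, there are $P$ arbitrarily close to $P_0$ for which an orbit
segment in $\cW$ crosses $[a,b]$ in the direction of increasing $\xi$. The cut-off
equals $1$ on $\cW$, so this is an orbit segment of $H$. Its actions follow
$\Gamma_j$ from one end to the other, up to an error that tends to $0$ with $s$.
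For $s$ small enough, it stays in $B_{r_0}$, starts in $B_{1/\nu}$ and ends outside
$\overline{B_r}$. Thus $(F+cF_*,P)\in\cG_\nu$. \qed

\subsection{Proof of Theorem \ref{precise}: divergence of the normal form}
We combine the polynomial argument of P\'erez-Marco \cite{PM} with poles that
accumulate at the origin, as in \cite{F}. Let $\om$ be non-resonant, and let
$\sum b_\alpha(F,P)I^\alpha$ be the BNF of $H_{F,P}$. In the normalization, each
factor coming from the perturbation raises the degree in $z$ by at least one. So
$b_\alpha$ is a continuous polynomial of degree at most $2|\alpha|$ on
$\cB_0\times\cB$. The set where the BNF converges is the union over $N$ of the
closed sets
\[
\{(F,P):\ |b_\alpha(F,P)|\leq N^{|\alpha|}\ \text{ for all }\alpha\}.
\]

Suppose that one of them contains a ball. Chebyshev's inequality for polynomials,
on the lines through the center of the ball, gives $|b_\alpha|\leq C^{|\alpha|}$ on
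the unit ball. Markov's inequality then gives a bound of the same type for the
coefficient of $c^2$ in $b_\alpha(cF,0)$, when $\|F\|\leq1$. Hence the $c^2$ term
of the BNF of $H_{cF,0}$ converges on a polydisc that does not depend on
$F\in\cB_0$.

Take $k=k_j$ and $F=\cos(k\cdot\theta)\prod_iI_i^{|k^{(i)}|/2}$. Then
$H_{cF,0}=h+cA(I)\cos(k\cdot\theta)$, where $A^2=h^{2m}\prod_iI_i^{|k^{(i)}|}$. One
Lie transform, with generator $cA\sin(k\cdot\theta)/(k\cdot\nabla h)$, shows that
the $c^2$ term of the BNF is
\[
-\frac14\,k\cdot\nabla\Big(\frac{A^2}{k\cdot\nabla h}\Big)
=\frac{A^2\,D^2h(k,k)}{4(k\cdot\nabla h)^2}-\frac{k\cdot\nabla A^2}{4\,k\cdot\nabla h}.
\]
Along $\Gamma_j$, the differentials of $h$ and $k\cdot\nabla h$ are independent,
since only the first one vanishes on $k$. So near any point of $\Gamma_j$ there are
points where $k\cdot\nabla h=0$ and $A^2D^2h(k,k)\neq0$. They are poles. Taking
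$\xi_1$ small and $j$ large in Lemma \ref{arcs}, we get poles arbitrarily close to
$0$, a contradiction. So the BNF converges only on a meagre set. \qed

\subsection{Proof of Theorem \ref{thmB}}
The sign condition on $\om$ served only to keep the actions positive. In Section
\ref{sec.res} we now take any $u\in\om^\perp$ with $Q(u,u)\neq0$, and we replace
the balls $B_r$ by the sets $\{|I|<r\}$. For $\cB$ we take the real series
$\sum c_{\alpha l}I^\alpha e^{il\cdot\theta}$, $l\in\cL$, with the norm
$\sum|c_{\alpha l}|(|\alpha|+|l|)!$, and we define $\cB_0$ as before. The two
density statements of Step 1 are immediate, and the rest of the proof that
$\cG_\nu$ is open and dense is unchanged. Since $m\geq2$, the torus $\{I=0\}$ is
invariant, with frequency vector $\om$. \qed

\end{document}
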